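\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\po}{{\hspace*{-1ex}}{\bf .  }}
\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\proof{\noindent\emph{Proof: }}
\def\qed{\hfill$\blacksquare$\par\vspace{2ex}}
\begin{document}

\title{Projective spaces as real Kaehler submanifolds\\
in subquadratic codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard isometric embedding of the complex projective space
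$\CP^n$ lies in a Euclidean space of dimension $n^2+2n$. We prove
that, for large $n$, it is far from being the smallest one: the whole
of $\CP^n$ admits a smooth isometric embedding in dimension
$O(n^{23/12})$. More generally, every simply connected Riemannian
symmetric space of dimension $m$, compact or not, has a global smooth
isometric embedding in dimension $O(m^{1.98})$.
\end{abstract}
{\renewcommand\thefootnote{}\footnotetext{2020 \textit{Mathematics
Subject Classification}: 53C42, 53C35, 53C55.}}

A \emph{real Kaehler submanifold} is an isometric immersion
$f\colon M^{2n}\to\R^{2n+p}$ of a Kaehler manifold. In this paper all
maps are of class $C^\infty$, and immersions are not required to be
substantial.
\vspace{1ex}

If $p$ is small compared with $n$, the Kaehler condition leaves little
room. For $p=3,4$ and complex rank larger than $p$, it follows from the
work of Dajczer and Gromoll \cite{DG}, Yan and Zheng \cite{YZ} and
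Chion and Dajczer \cite{CD1} that a non-holomorphic $f$ is, locally on
an open dense subset, a holomorphic submanifold of a larger real
Kaehler submanifold. Higher codimensions are treated in \cite{CD2}.
These results exploit the Gauss equation in the range $p<n$. The most
basic compact Kaehler manifold lies outside that range, and for it even
the order of magnitude of the least codimension is unknown.
\vspace{1ex}

Assigning to a line its orthogonal projection embeds $\CP^n$, with the
Fubini-Study metric, isometrically into $\R^{n^2+2n}$. This is one of
the standard embeddings of symmetric spaces studied by Kobayashi
\cite{Ko}. Agaoka and Kaneda \cite{AK1} asked whether the standard
embeddings have the least possible dimension. They showed in
\cite{AK2} that this is so, even locally, for the quaternionic and the
Cayley projective planes. In \cite{AK3} they proved that no open subset
of $\CP^n$ embeds isometrically in $\R^{4n-3}$, and none of $\HP^n$ in
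$\R^{8n-4}$. As for upper bounds, the theorems of Nash \cite{Na2} and
G\"unther \cite{Gu} are also quadratic in $n$, and we know of no
published global embedding of these spaces that improves on the
standard one.

Our main result answers the question in the negative, by embeddings of
the entire manifold.

\begin{theorem}\po\label{main}
There is a constant $C$ such that, for every $n$, the projective spaces
$\CP^n$ and $\HP^n$ admit smooth isometric embeddings into $\R^N$ with
$N\leq Cn^{23/12}$.
\end{theorem}

Composing with holomorphic embeddings, as in the Kaehler extensions of
\cite{CD1}, we obtain the following.

\begin{corollary}\po
Any complex submanifold of $\CP^n$ with the induced metric is an
embedded real Kaehler submanifold of $\R^N$ with $N\leq Cn^{23/12}$.
In particular, for large $n$ the standard embedding of the complex
quadric does not have the least dimension either.
\end{corollary}

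The method is not limited to rank one or to compact spaces.

\begin{theorem}\po\label{general}
There is a constant $C$ such that every simply connected Riemannian
symmetric space of dimension $m$ admits a smooth isometric embedding
into $\R^N$ with $N\leq Cm^{1.98}$. For spaces of noncompact type one
can take $N\leq Cm^{23/12}$.
\end{theorem}

The proofs start from an algebraic identity and a perturbation lemma.
These only handle small perturbations of a flat metric, and two
obstacles separate them from a global embedding. First, the metrics at
hand contain squares of non-closed one-forms that are not small.
Theorem~\ref{twist} realizes such a square, whatever its size, at a
subquadratic cost. Second, $\CP^n$ cannot be covered by fewer than
$n+1$ contractible open sets, so gluing embeddings of charts would lose
all that was gained. We split the metric instead into many small
pieces, indexed by the lines of a finite plane, and let each piece use
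its own charts. At any point only a bounded number of charts per piece
is in use on average, and the others can be made to occupy no room in
the target.

Some of the ideas come from elsewhere. The rapidly turning circles go
back to Nash \cite{Na1}, and their use with cutoff functions is standard
\cite{Gr}. The shifted grids are those of Ostrand \cite{Os}. The
algebraic identity is related to the subquadratic sums of squares
formulas of Hrube\v{s} \cite{Hr}; see the Appendix. In its proof, the
splitting of a tensor power at half its degree is in the spirit of
\cite{CLP}, and the use of random Pauli bases is borrowed from
\cite{HKP}.

We do not claim that the exponents are optimal, and we prove no new
lower bound. The constants are large, so nothing is said about small
$n$. Compact quotients of the spaces of noncompact type are not covered.

\section{A class of realizable forms}

In this section we realize squares of one-forms in low dimension.
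Nothing here depends on symmetry.
\vspace{1ex}

Throughout the paper $\tau=11/6$. The letter $C$ and the symbol $O$
refer to absolute constants, which may change from line to line. We fix
a smooth function $\varphi$ with support in $(-1,1)$ such that
$\sum_{j\in\mathbb Z}\varphi(s-j)^2=1$.

Let $X$ be a compact subset of a manifold. Maps and symmetric
$2$-tensors, the latter called \emph{forms}, are assumed to be smooth
near $X$. For a map $u$ into a Euclidean space we write
$|du|^2=\sum du_i^2$. Let $N(g)\in\{0,1,\dots,\infty\}$ be the least
$N$ such that $g=|dF|^2$ near $X$ for some map $F$ into $\R^N$, and set
$$
N(g\mid h)=\sup_{\e>0}N(g+\e h).
$$
These numbers do not change if a form is multiplied by a positive
constant, and they do not increase under pull-back. Moreover,
$$
N(g+g')\leq N(g)+N(g'),\qquad
N(g+g'\mid h+h')\leq N(g\mid h)+N(g'\mid h').
$$
We use the theorem of Nash \cite{Na2} in the following form: \emph{if
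$X\subset\R^r$ and $g$ is positive definite on $X$, then $N(g)$ is
bounded in terms of $r$ alone.} This follows from the compact case by
extending $g$ to a sphere.

A \emph{program of length $s$} on $u=(u_1,\dots,u_r)$ is a list of
functions $u_1,\dots,u_s$ such that for $j>r$ we have
$$
u_j=\Phi_j(u_{j'},u_{j''})\;\;\mbox{with}\;\;j',j''<j,
$$
where $\Phi_j$ is any function that is smooth near the image of $X$.
The members of the list are said to be \emph{computed from $u$ in $s$
steps}. A form has \emph{size at most $s$ over $u$} if, for some
program of length at most $s$ on $u$, it is a sum of at most $s$ forms,
each of them pulled back from an open subset of $\R^3$ by three members
of the list. No positivity is required.

\begin{lemma}\po\label{perturb}
If $h$ has size at most $s$ over $u$, then $N(|du|^2+\delta h)\leq Cs$
whenever $|\delta|$ is small enough. Consequently, any form $g$
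satisfies
\be\label{change}
N(g\mid |du|^2)\leq N(g\mid h)+Cs.
\ee
\end{lemma}

\proof Let $h=\sum h_i$, where $h_i$ is pulled back by
$(u_{i_1},u_{i_2},u_{i_3})$. For a large constant $\Lambda$, the forms
$$
e_j=\Lambda(du_{j'}^2+du_{j''}^2)-du_j^2,\qquad
h_i^\pm=\Lambda(du_{i_1}^2+du_{i_2}^2+du_{i_3}^2)\pm h_i
$$
are pulled back from positive definite forms in two or three variables.
Hence each of them has $N\leq C$. Let $0<\beta<1$ and
$|\delta|\leq\beta^{s+1}$. Taking $\pm$ to be the sign of $\delta$, we
have
$$
|du|^2+\delta h=\sum_{j>r}\beta^je_j+|\delta|\sum_ih_i^\pm
+\sum_jc_j\,du_j^2
$$
with constants $c_j\geq\beta^j-5s\Lambda\beta^{j+1}$. These are
positive for small $\beta$, which gives the first claim. The second
follows from
$g+\e|du|^2=(g+\e\delta h)+\e(|du|^2-\delta h)$.\qed

The next form obviously has size $O(r^2)$. All savings in this paper
originate in the fact that its size is smaller.

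\begin{lemma}\po\label{identity}
On any compact subset of $\R^{4r}$ with coordinates $w=(x,x',y,y')$,
the form $\Omega=\<x',dx\>\<y',dy\>$ has size $O(r^\tau)$ over $w$.
\end{lemma}

\proof We may compute with complex valued functions. In fact, a complex
arithmetic operation consists of boundedly many real ones, and the real
part of $f\,du\,dv$ is a sum of four real terms of the same kind. We
also use that the $\nu$-th tensor power of a fixed $e\times e$ matrix,
$e=2,4$, can be applied to a vector in $O(\nu e^\nu)$ steps, by treating
one factor at a time.

Let $V=(\C^2)^{\otimes\nu}$ and let $[\,,\,]$ be the $\nu$-th tensor
power of the determinant. Its matrix is a signed permutation. Thus, if
$\ell2^\nu\geq r$, it suffices to consider
$$
\Omega=\sum_{i,j=1}^\ell[dx_i,x_i'][dy_j,y_j'],
\qquad x_i,x_i',y_j,y_j'\in V.
$$
Let $\sigma_0$ be the identity and $\sigma_1,\sigma_2,\sigma_3$ the
Pauli matrices. For a word $I\in\{0,1,2,3\}^\nu$, let $\sigma_I$ be the
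corresponding tensor product, $|I|$ the number of nonzero letters and
$B_I(x,y)=[x,\sigma_Iy]$.

For $\nu=1$, the Pl\"ucker relation reads
$$
[x,x'][y,y']=U-U',\;\;\mbox{where}\;\;
U=[x,y][x',y'],\;\;U'=[x,y'][x',y].
$$
Applying $A=\frac12\sum_c\tr(A\sigma_c)\sigma_c$ to the matrix
$A=y\,[x,\cdot\,]$ gives
$$
U'=\tfrac12\sum_{c=0}^3B_c(x,y)B_c(x',y').
$$
Each $B_c$ is symmetric or skew-symmetric. Permuting the variables, we
see that both $U$ and $U'$ lie in the span of each of the three families
$$
B_c(x,y)B_c(x',y'),\qquad B_c(x,y')B_c(x',y),\qquad B_c(x,x')B_c(y,y').
$$
In the first family $U$ is the member with $c=0$, and in the second
family $U'$ is.

For general $\nu$, expand $(U-U')^{\otimes\nu}$. Let $T_1$ be the sum of
the terms with at least $\nu/2$ factors $U$, and $T_2$ the sum of the
others. Then $[x,x'][y,y']=T_1+T_2$, and there are constants such that
\begin{align*}
T_1(x,x',y,y')&=\sum_{|I|\leq\nu/2}c_IB_I(x,y)B_I(x',y'),\\
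T_2(x,x',y,y')&=\sum_{|I|\leq\nu/2}c'_IB_I(x,y')B_I(x',y)
=\sum_Ic''_IB_I(x,x')B_I(y,y').
\end{align*}
Set $\Phi=\sum_Ic_I''\big(\sum_jB_I(y_j,y_j')\big)\sigma_I$. The last
expression for $T_2$ and the Leibniz rule yield
\be\label{three}
\Omega=\sum_{i,j}T_1(dx_i,x_i',dy_j,y_j')
-\sum_{i,j}T_2(dx_i,x_i',y_j,dy_j')+\sum_i[dx_i,(d\Phi)x_i'].
\ee
The matrix $\Phi$ is obtained from $\sum_jy_j\otimes y_j'$ by two tensor
powers of $4\times4$ matrices and a diagonal scaling. Hence the last sum
in \eqref{three} has size $O((\ell+\nu)4^\nu)$.

Next we estimate the size of $T_1(dx,x',dy,y')$. Say that
$K\in\{1,2,3\}^\nu$ \emph{covers} $I$ if every nonzero letter of $I$
agrees with the corresponding letter of $K$. A random $K$ covers a given
$I$ with probability $3^{-|I|}$. Since there are $4^\nu$ words $I$,
some set of $O(\nu3^{\nu/2})$ words $K$ covers all those with
$|I|\leq\nu/2$. Assign each such $I$ to one $K$ that covers it.

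Fix $K$ and identify the words that it covers with their supports in
$\{0,1\}^\nu$. The corresponding $\sigma_I$ are diagonal in a product
basis $e_\alpha$, $\alpha\in\{0,1\}^\nu$, with eigenvalues
$(-1)^{\alpha\cdot I}$. If $y=\sum\eta_\alpha(y)e_\alpha$ and
$\xi_\alpha(x)=[x,e_\alpha]$, then
$$
B_I(x,y)=\sum_\alpha(-1)^{\alpha\cdot I}\xi_\alpha(x)\eta_\alpha(y).
$$
Thus the part of $T_1(dx,x',dy,y')$ assigned to $K$ is
$$
\sum_\alpha f_\alpha\,d\xi_\alpha(x)\,d\eta_\alpha(y),\qquad
f_\alpha=\sum_{I\;\mathrm{assigned\;to}\;K}
(-1)^{\alpha\cdot I}c_IB_I(x',y').
$$
All these functions are obtained by a bounded number of tensor powers of
$2\times2$ matrices and entrywise products, hence in $O(\nu2^\nu)$
steps. Therefore $T_1(dx,x',dy,y')$ has size $O(\nu^2(2\sqrt3)^\nu)$.
The same argument applies to $T_2(dx,x',y,dy')$, using the first
expression for $T_2$.

By \eqref{three}, the size of $\Omega$ is
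$O(\ell^2\nu^2(2\sqrt3)^\nu+(\ell+\nu)4^\nu)$. Take the least
$\nu\geq1$ with $(4/\sqrt3)^\nu\geq r$ and
$\ell=\lceil(2/\sqrt3)^\nu\rceil$. The size is then
$O(\nu^2(8/\sqrt3)^\nu)$, and
$\log(8/\sqrt3)/\log(4/\sqrt3)<1.829<\tau$.\qed

In the following lemma it is essential that $\beta$ does not depend on
the derivatives of $p$ and $p'$.

\begin{lemma}\po\label{small}
Given $r$, $\e>0$ and $R>0$, there is $\beta>0$ with the following
property. If $p,p',y$ are maps into $\R^r$ with $|p_i|\leq\beta$ and
$|p_i'|\leq R$ on $X$, then
$$
N\big(\e|dy|^2+\<p,dy\>\<p',dy\>\;\big|\;|dp|^2+|dp'|^2\big)
\leq Cr^\tau.
$$
\end{lemma}

\proof By Lemmas \ref{perturb} and \ref{identity}, there is
$\delta=\delta(r)>0$ such that $N(|dw|^2+\delta\Omega)\leq Cr^\tau$ on
the cube $[-1,1]^{8r}$. Suppose first that $|p_i|,|p_i'|\leq1$. Given
$\omega>0$, set $\theta_i=y_i/\omega$ and map $X$ into the cube by
$$
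w=\big((\cos\theta_i,\sin\theta_i)_i,\;
(p_i(-\sin\theta_i,\cos\theta_i))_i,\;
(\cos\theta_i,\sin\theta_i)_i,\;
(p_i'(-\sin\theta_i,\cos\theta_i))_i\big).
$$
The pull-back of $\omega^2(|dw|^2+\delta\Omega)$ is
$$
\sum_i(2+p_i^2+p_i'^2)dy_i^2+\omega^2(|dp|^2+|dp'|^2)
+\delta\<p,dy\>\<p',dy\>.
$$
Add the $r$ forms $(3-p_i^2-p_i'^2)dy_i^2+\omega^2(dp_i^2+dp_i'^2)$,
each of them positive definite in three variables. Since $\omega$ is
arbitrary, we obtain
$$
N\big(5|dy|^2+\delta\<p,dy\>\<p',dy\>\;\big|\;|dp|^2+|dp'|^2\big)
\leq Cr^\tau.
$$
In the general case take $\beta=\e\delta/5R$, apply this to $p/\beta$
and $p'/R$, and use \eqref{change}.\qed

We now remove the smallness assumption. Rounding the coefficients of a
one-form makes it closed except for the few coefficients that are near
a jump, and this leads to a recursion.

\begin{theorem}\po\label{twist}
Any maps $p,y$ into $\R^r$ satisfy
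$$
N\big(\<p,dy\>^2\;\big|\;|dp|^2+|dy|^2\big)\leq Cr^\tau.
$$
\end{theorem}

\proof Let $E(r)$ be the supremum of the left hand side over all
$X,p,y$. It is nondecreasing in $r$, and it is finite by the theorem of
Nash in $\R^{2r}$. Set $L=500$. We show that
\be\label{recursion}
E(r)\leq L\,E(\lfloor5r/L\rfloor)+Cr^\tau\;\;\mbox{if}\;\;r\geq3L.
\ee
Since $L(5/L)^\tau<1/2$, the result then follows by induction.

Fix $\e>0$ and $R\geq1$ with $|p_i|\leq R$ on $X$, and write
$\lambda=\<p,dy\>$. Let $\beta\leq1$ be given by Lemma \ref{small} for
$r$, $\e/2L$ and $3R$. For $1\leq l\leq L$ choose smooth functions
$s_l,\chi_l,\kappa_l$ on $\R$ such that:
\begin{itemize}
\item[(i)] $|s_l(v)-v|\leq\beta$ for all $v$;
\item[(ii)] $\chi_l=1$ near $\supp s_l'$, and $\kappa_l=1$ on
$\supp\chi_l$;
\item[(iii)] $0\leq\kappa_l\leq1$, and the $\kappa_l$ have pairwise
disjoint supports.
\end{itemize}
For instance, let $s_l$ be a staircase that rises only on short
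intervals around the points of $\beta(\mathbb Z+l/L)$. By (iii), the
functions $k_l=\sum_i\kappa_l(p_i)$ satisfy $\sum_lk_l\leq r$, so at
each point one of them is at most $r/L$. Hence there are smooth
functions $f_l$ of $(k_1,\dots,k_L)$ such that $\sum f_l^2=1$ and
$k_l\leq2r/L$ on $\supp f_l$.

With $\lambda_l=\sum_is_l(p_i)dy_i$ we have
\be\label{split}
\lambda^2=\sum_l(f_l\lambda_l)^2
+\sum_lf_l^2(\lambda-\lambda_l)(\lambda+\lambda_l).
\ee
The coefficients of $f_l^2(\lambda-\lambda_l)$ are bounded by $\beta$,
and those of $\lambda+\lambda_l$ by $3R$. They are computed from $p$ in
$O(r)$ steps. Thus Lemma \ref{small} gives a form $h_0$ of size $O(r)$
over $(p,y)$ such that
\be\label{error}
N\Big(\frac\e2|dy|^2+\sum_lf_l^2(\lambda-\lambda_l)(\lambda+\lambda_l)
\;\Big|\;h_0\Big)\leq Cr^\tau.
\ee

Now fix $l$. Then
$$
f_l\lambda_l=f_l\,d\phi+\sum_iu_i\,dp_i,\;\;\mbox{where}\;\;
\phi=\sum_is_l(p_i)y_i,\;\;u_i=-f_ly_is_l'(p_i).
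$$
At each point few of the $u_i$ are nonzero, and we pack them together.
Let $t_i=\sum_{i'\leq i}\kappa_l(p_{i'})$. Let $\tilde\varphi$ be
supported in $(-1,1)$ and equal to $1$ near $\supp\varphi$. For the
integers $0\leq j\leq4r/L+1$ set
$$
U_j=\sum_iu_i\,\varphi(2t_i-j)^2,\qquad
V_j=\sum_ip_i\,\chi_l(p_i)\,\tilde\varphi(2t_i-j).
$$
The $i$-th summands are supported in the closed set where
$p_i\in\supp\chi_l$ and $2t_i-j\in\supp\tilde\varphi$. For fixed $j$
these sets are pairwise disjoint, because $t_i-t_{i'}\geq1$ if $i'<i$
and $p_i\in\supp\chi_l$. Hence $V_j=p_i$ near the support of the $i$-th
summand of $U_j$. Since $0\leq t_i\leq2r/L$ on $\supp u_i$, it follows
that
$$
f_l\lambda_l=f_l\,d\phi+\sum_jU_j\,dV_j.
$$
This expression has at most $4r/L+3\leq5r/L$ terms. Therefore
\be\label{mainterm}
N((f_l\lambda_l)^2\mid h_l)\leq E(\lfloor5r/L\rfloor),\qquad
h_l=df_l^2+d\phi^2+|dU|^2+|dV|^2.
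\ee
Again by disjointness, $|dU|^2+|dV|^2$ is a sum over $i$ of forms pulled
back by $(u_i,p_i,t_i)$. Thus $h_l$ has size $O(r)$ over $(p,y)$.

From \eqref{split}, \eqref{error}, \eqref{mainterm} and \eqref{change}
we obtain
$$
N\Big(\lambda^2+\frac\e2|dy|^2+\frac\e2(|dp|^2+|dy|^2)\Big)
\leq L\,E(\lfloor5r/L\rfloor)+Cr^\tau.
$$
Adding $\frac\e2|dp|^2$ costs $r$ further dimensions, and
\eqref{recursion} follows.\qed

Theorem \ref{twist} and \eqref{change} give the statement that is used
in the sequel.

\begin{corollary}\po\label{squares}
Let $\lambda_j=\sum_{i=1}^{r_j}p_{ji}\,dy_{ji}$ be finitely many
one-forms such that all the functions $p_{ji},y_{ji}$ together are
computed from $u$ in $s$ steps. Then
$$
N\Big(\sum_j\lambda_j^2\;\Big|\;|du|^2\Big)
\leq C\Big(s+\sum_jr_j^\tau\Big).
$$
\end{corollary}

\section{The proof of Theorem \ref{main}}

It takes no more work to treat all Grassmannians, and the reader
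interested only in Theorem \ref{main} may set $k=1$. Let $\F$ be $\R$,
$\C$ or the quaternions. For matrices over $\F$, we denote by $\tr$ the
real part of the trace, and $|A|^2=\tr A^*A$. Identities that involve
matrices of one-forms are understood to be evaluated on a tangent
vector. The inverse of a positive definite $k\times k$ matrix $G$, its
Cholesky factor $A$ with $G=AA^*$, and $A^{-1}$ are computed from $G$ in
$O(k^3)$ steps.

\begin{lemma}\po\label{segre}
If $x_1,\dots,x_q$ are $k\times k$ matrices of functions, then
$$
N\Big(\sum_{a\neq b}|d(x_ax_b^*)|^2\;\Big|\;\sum_a|dx_a|^2\Big)
\leq Ck^6q^\tau.
$$
\end{lemma}

\proof Split the indices into two halves, and let $x$ and $y$ be the
matrices obtained by stacking the blocks of each half. The terms with
$a,b$ in different halves add up to $2|d(xy^*)|^2$. We repeat this
inside each half. Since $\tau>1$, the costs at the successive levels
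form a geometric series. By \eqref{change}, it therefore suffices to
show that
\be\label{bipartite}
N\big(|d(xy^*)|^2\;\big|\;|dx|^2+|dy|^2\big)\leq Ck^6q^\tau.
\ee

Given $\e>0$, write $G=x^*x+\e I=AA^*$ and $H=y^*y+\e I=BB^*$, and set
$\xi=x^*dx$ and $\zeta=y^*dy$. Expanding both sides shows that
\begin{align}
|d(xy^*)|^2+\e(|dx|^2+|dy|^2)
={}&\tr B^*(dx^*dx-\xi^*G^{-1}\xi)B\nonumber\\
&+\tr A^*(dy^*dy-\zeta^*H^{-1}\zeta)A\label{complete}\\
&+|A^{-1}\xi B+A^*\zeta^*(B^*)^{-1}|^2.\nonumber
\end{align}
Let $q'$ be the number of blocks of $x$. For a set $v$ of these blocks,
put
$$
\xi_v=\sum_{a\in v}x_a^*dx_a,\qquad
G_v=\sum_{a\in v}\Big(x_a^*x_a+\frac{\e}{q'}I\Big).
$$
If $v$ is the disjoint union of nonempty sets $v'$ and $v''$, and
$\theta_v=G_{v'}^{-1}\xi_{v'}-G_{v''}^{-1}\xi_{v''}$, then
$$
\xi_{v'}^*G_{v'}^{-1}\xi_{v'}+\xi_{v''}^*G_{v''}^{-1}\xi_{v''}
-\xi_v^*G_v^{-1}\xi_v
=\theta_v^*(G_{v'}^{-1}+G_{v''}^{-1})^{-1}\theta_v.
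$$
Summing over the inner nodes $v$ of a tree of successive halvings gives
$$
dx^*dx-\xi^*G^{-1}\xi=\sum_adx_a^*(I-x_aG_a^{-1}x_a^*)dx_a
+\sum_v\theta_v^*(G_{v'}^{-1}+G_{v''}^{-1})^{-1}\theta_v.
$$
All the matrices in parentheses are positive definite, and we take their
Cholesky factors. Then each node $v$, leaves included, contributes to
\eqref{complete} the squares of $O(k^2)$ real one-forms. Each of these
has $O(k^2|v|)$ terms in the differentials of the entries of $x$, and
their coefficients take $O(k^4|v|)$ further steps.

The same applies to $y$, and the last term in \eqref{complete} is like
the contribution of a root. We have $\sum_v|v|^\tau\leq Cq^\tau$ and
$2+2\tau<6$. By Corollary \ref{squares}, the form \eqref{complete} plus
$\e(|dx|^2+|dy|^2)$ has $N\leq Ck^6q^\tau$. This is
\eqref{bipartite}.\qed

For $\beta>0$, the curve
$s\mapsto\frac{\beta}{\sqrt3}(e^{is/\beta},e^{i\sqrt2s/\beta})$ is
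injective and has unit speed and constant norm. Applying it to each
coordinate gives, for any $\e>0$, an injective isometric immersion
$\Gamma_\e\colon\R^R\to\R^{4R}$ with $|\Gam_\e|=\e$. For a function
$f$ and a map $F$ into $\R^R$, we have
\be\label{cone}
|d(f\,\Gamma_\e(F))|^2=f^2|dF|^2+\e^2df^2.
\ee
The next lemma glues many maps at a cost that depends only on how many
of them are used at one point.

\begin{lemma}\po\label{glue}
Let $f_j,\kappa_j$, $1\leq j\leq J$, be functions on a compact manifold
such that $\kappa_j\geq0$, $\kappa_j=1$ on $\supp f_j$ and
$\sum_j\kappa_j\leq r$, where $r\geq1$. Let $F_j$ be maps into $\R^R$
defined near $\supp f_j$. Then there is a form $h$ of size $O(J)$ over
$(f_j,\kappa_j)_j$ such that for any $\e>0$ there is a map $F$ into
$\R^N$, $N\leq CrR$, with
$$
|dF|^2=\sum_jf_j^2|dF_j|^2+\e^2h.
$$
Moreover, the values at a point of $F$ and of all the $f_j,\kappa_j$
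determine the value of $F_j$ whenever $f_j\neq0$ there.
\end{lemma}

\proof Set $t_j=\kappa_1+\dots+\kappa_j$. Let $F$ have the components
$$
F^l=\sum_jf_j\,\varphi(2t_j-l)\,\Gamma_\e(F_j)
$$
for the integers $0\leq l\leq2r+1$. If $i<j$, then $t_j-t_i\geq1$ on
$\supp f_j$. Hence the summands of $F^l$ have pairwise disjoint
supports. By \eqref{cone}, the formula holds with
$$
h=\sum_j\sum_l\big(d(f_j\varphi(2t_j-l))\big)^2,
$$
where the inner sum is pulled back by $(f_j,t_j)$. For the last claim,
choose $l$ with $\varphi(2t_j-l)\neq0$ and use that $\Gamma_\e$ is
injective.\qed

For a prime $q$, the affine plane $\mathbb Z_q^2$ has $q^2+q$ lines.
Each point lies on $q+1$ of them, and each pair of distinct points on
exactly one.

\begin{lemma}\po\label{lines}
The points of each line $T$ can be ordered so that every
$Z\subset\mathbb Z_q^2$ with $|Z|\leq q^2/4$ has the following
properties:
\begin{itemize}
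\item[(i)] At most $4q$ lines are contained in $Z$.
\item[(ii)] $\sum_Tr_T(Z)\leq Cq^2$, where $r_T(Z)$ is the length of the
longest initial segment of $T$ contained in $Z$.
\end{itemize}
\end{lemma}

\proof Counting points and pairs of points gives
$$
\sum_T\big(|T\cap Z|-|Z|/q\big)^2=q|Z|-|Z|^2/q\leq q^3/4.
$$
Hence at most $4q$ lines satisfy $|T\cap Z|>q/2$. This proves (i), and
these lines contribute at most $4q^2$ to the sum in (ii).

Order the lines independently and uniformly at random. For each of the
remaining lines, $r_T(Z)\geq j$ has probability at most $2^{-j}$, so the
expectation of $(3/2)^{r_T(Z)}$ is at most $4$. Thus these lines
contribute more than $Cq^2$ with probability at most
$4^{q^2+q}(2/3)^{Cq^2}$. For large $C$ this is less than $2^{-q^2}$, and
there are at most $2^{q^2}$ sets $Z$.\qed

The \emph{standard metric} of a Grassmannian is $|dP|^2$, where $P$ is
the orthogonal projection onto the variable subspace.

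\begin{proposition}\po\label{compact}
Let $M$ be the Grassmannian of $k$-planes in $\F^{n+k}$, $1\leq k\leq n$,
with its standard metric $g$, and let $m$ be its real dimension. Then
$M$ admits an isometric embedding into $\R^N$ with
$N\leq Ck^6m^{23/12}$.
\end{proposition}

\proof Take a prime $q$ with $4m\leq q^2\leq Cm$. Choose linear maps
$\pi_a\colon\F^{n+k}\to\F^k$, $a\in\mathbb Z_q^2$, without common kernel
and such that for every $S\in M$ at most $m$ of the restrictions
$\pi_a|_S$ are singular. A generic choice will do. In fact, the pairs
$(S,(\pi_a))$ for which $m+1$ given restrictions are singular form a
semialgebraic set of codimension at least $m+1$. Its projection to the
space of families $(\pi_a)$ thus has positive codimension.

Give $\F^{n+k}$ the inner product induced by the injection $(\pi_a)_a$,
which does not change the isometry class of $M$. Let $z_a$ be the
$k\times k$ matrix of $\pi_a|_S$ in an orthonormal basis of $S$. The
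matrices $P_{ab}=z_az_b^*$ do not depend on that basis. They are the
blocks of the projection onto $S$, hence they determine $S$ and
$g=\sum_{a,b}|dP_{ab}|^2$. Setting $u=(P_{aa})_a$ and $\gamma=1/(2q+2)$,
we obtain
\be\label{design}
g=\frac12|du|^2+\sum_Tg_T,\qquad
g_T=\sum_{a\neq b\in T}|dP_{ab}|^2+\gamma\sum_{a\in T}|dP_{aa}|^2,
\ee
where $T$ runs over the lines.

Let $\mu_a\geq0$ be the determinant of $P_{aa}$ as a real linear map. It
vanishes exactly where $z_a$ is singular, and it is computed in $O(k^4)$
steps from the traces of the powers of $P_{aa}$. By compactness there is
$\rho>0$ such that, at every point of $M$, the set
$$
Z=\{a\colon\mu_a\leq4\rho\}
$$
has at most $m\leq q^2/4$ elements.
\vspace{1ex}

\noindent\emph{Step 1: One line in one chart.} Fix a line $T$ and
$c\in T$, and work on $X=\{\mu_c\geq\rho\}$. Let $v=(P_{ac})_{a\in T}$.
Write $P_{cc}=AA^*$ and $x_a=P_{ac}(A^*)^{-1}$. Since $z_c$ is
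invertible,
$$
x_ax_b^*=P_{ac}P_{cc}^{-1}P_{cb}=P_{ab}\;\;\mbox{for}\;\;a,b\in T.
$$
The $x_a$ are computed from $v$ in $O(qk^3)$ steps. We have
$$
g_T=\frac\gamma2|dv|^2+\Big(\frac\gamma2|dv|^2
+\sum_{a\neq b\in T\setminus\{c\}}|d(x_ax_b^*)|^2\Big)+g',
$$
where $g'$ is a sum of $O(qk^2)$ squares of differentials. By Lemma
\ref{segre} and \eqref{change}, there is a map $F_{T,c}$, defined near
$X$ and with values in dimension $O(k^6q^\tau)$, such that
$|dF_{T,c}|^2=g_T$. A nonzero multiple of $v$ is among its components,
so $F_{T,c}$ determines $P_{ab}$ for all $a,b\in T$.

There is also the obvious map $F_{T,\infty}$, whose components are
multiples of these $P_{ab}$. It has the same two properties and is
defined on all of $M$, but it takes values in dimension $O(k^2q^2)$.
\vspace{1ex}

\noindent\emph{Step 2: The choice of charts.} Let
$\vartheta\colon\R\to[0,\pi/2]$ be smooth, equal to $0$ on
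$(-\infty,\rho]$ and to $\pi/2$ on $[2\rho,\infty)$. Let
$\psi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,3\rho]$ and
to $0$ on $[4\rho,\infty)$. Order the lines by Lemma \ref{lines}. For
$c\in T$ set
$$
f_{T,c}=\sin\vartheta(\mu_c)\prod_{a<c}\cos\vartheta(\mu_a),\qquad
\kappa_{T,c}=\prod_{a<c}\psi(\mu_a),
$$
where the products run over the points of $T$ that precede $c$. Also set
$$
f_{T,\infty}=\prod_{a\in T}\cos\vartheta(\mu_a),\qquad
\kappa_{T,\infty}=\prod_{a\in T}\psi(\mu_a).
$$
Then $f_{T,\infty}^2+\sum_cf_{T,c}^2=1$ and
$\supp f_{T,c}\subset\{\mu_c\geq\rho\}$. Each $\kappa$ equals $1$ on the
support of the corresponding $f$. Moreover, Lemma \ref{lines} gives
$$
\sum_T\sum_{c\in T}\kappa_{T,c}\leq\sum_T(1+r_T(Z))\leq Cq^2,\qquad
\sum_T\kappa_{T,\infty}\leq4q.
$$
Reusing the partial products, we compute all these functions from $u$ in
$O(q^2k^4+q^3)$ steps.
\vspace{1ex}

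\noindent\emph{Step 3: Gluing.} Apply Lemma \ref{glue} to the family
$F_{T,c}$, and separately to the family $F_{T,\infty}$. We obtain a form
$h$ of size $O(q^2k^4+q^3)$ over $u$ and, for any $\e>0$, a map $F$ with
values in dimension
$$
O(q^2\cdot k^6q^\tau+q\cdot k^2q^2)
$$
such that $|dF|^2=\sum_Tg_T+\e^2h$. If $\e$ is small, Lemma
\ref{perturb} gives a map $F'$ with values in dimension $O(q^2k^4+q^3)$
such that $|dF'|^2=\frac14|du|^2-\e^2h$. By \eqref{design}, the map
$(u/2,F,F')$ is an isometric immersion of $M$ in dimension
$O(k^6q^{2+\tau})=O(k^6m^{23/12})$.

It remains to see that it is injective. The value of $u$ determines all
the functions of Step 2. For each $T$, some $f_{T,c}$ or $f_{T,\infty}$
is nonzero. By Lemma \ref{glue} and Step 1, the value of $F$ then
determines $P_{ab}$ for all $a,b\in T$. Any two points lie on a line, so
$S$ is determined.\qed

\noindent\emph{Proof of Theorem \ref{main}:} Take $k=1$ in Proposition
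\ref{compact}. The standard metric is a constant multiple of the
Fubini-Study metric.\qed

\section{The proof of Theorem \ref{general}}

Two more facts are needed. The noncompact dual of the Grassmannian of
$k$-planes in $\F^{n+k}$ is the domain $D$ of $n\times k$ matrices $x$
with $x^*x<I$, endowed with the metric
$$
g=\tr\big((I-x^*x)^{-1}dx^*(I-xx^*)^{-1}dx\big).
$$

\begin{proposition}\po\label{noncompact}
If $1\leq k\leq n$, then $(D,g)$ admits an isometric embedding into
$\R^N$ with $N\leq Ck^2n^\tau\leq C(kn)^{23/12}$.
\end{proposition}

\proof Let $G=(I-x^*x)^{-1}\geq I$. Write $G=AA^*$ and
$G-\frac12I=BB^*$, and set $y=xA$. Since $(I-xx^*)^{-1}=I+xGx^*$, we have
$$
g=\frac12|dx|^2+g',\qquad g'=|dx\,B|^2+|y^*dy-(y^*x)\,dA|^2.
$$
Thus $g'$ is the sum of the squares of $O(nk)$ real one-forms with
$O(k)$ terms and of $O(k^2)$ real one-forms with $O(n)$ terms. The
functions involved, as well as the proper function $\rho=\tr G$, are
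computed from $x$ in $O(nk^2)$ steps. Corollary \ref{squares} gives
$N(g'\mid|dx|^2)\leq Ck^2n^\tau$ on every compact subset of $D$.

For an integer $j\geq0$, consider the compact set
$X_j=\{|\rho-j|\leq1\}$ and write
$$
g-\delta_jd\rho^2=\tfrac16|dx|^2+\big(\tfrac16|dx|^2-\delta_jd\rho^2\big)
+\big(g'+\tfrac16|dx|^2\big).
$$
By Lemma \ref{perturb}, for some $\delta_j>0$ this form is induced near
$X_j$ by an injective map $F_j$ into $\R^R$, where $R\leq Ck^2n^\tau$
does not depend on $j$. Let $F^0$ and $F^1$ be the sums of the maps
$\varphi(\rho-j)\Gamma_{\e_j}(F_j)$ over the even and the odd $j$,
respectively. In each sum the supports are pairwise disjoint. By
\eqref{cone},
$$
|dF^0|^2+|dF^1|^2=g-\omega(\rho)d\rho^2,\qquad
\omega(s)=\sum_j\big(\delta_j\varphi(s-j)^2-\e_j^2\varphi'(s-j)^2\big).
$$
The sum is locally finite, so the $\e_j$ can be chosen to make
$\omega>0$ on $[0,\infty)$. If $\psi'=\sqrt\omega$, then
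$(F^0,F^1,\psi(\rho))$ is an isometric immersion. It is injective, since
its value determines $\rho$ and then the value of some $F_j$. It is an
embedding because $\rho$ is proper and $\psi$ is increasing.\qed

\begin{lemma}\po\label{cover}
Let $M'\subset\R^K$, $K\geq2$, be a compact submanifold and let
$\pi\colon M\to M'$ be a finite Riemannian covering. Then $M$ admits an
isometric embedding into $\R^N$ with $N\leq CK\log^2K$.
\end{lemma}

\proof Let $u$ be the inclusion of $M'$. Take $\beta>0$ so small that
the part of $M'$ in any cube of side $2\pi\beta$ lies in an evenly
covered open set. Let $J$ be the power of two with $K<J\leq2K$. The
polynomial $Q(\zeta)=\prod_{j=1}^K(\zeta-e^{iu_j/\beta})$ cannot vanish
at all the points $\zeta_l=e^{2\pi il/J}$, $1\leq l\leq J$. Hence, for a
suitable smooth function $\chi$ that vanishes near $0$, the functions
$f_l=\chi(|Q(\zeta_l)|^2)$ have no common zero on $M'$. We multiply the
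factors of $Q$ along a binary tree and evaluate the product, both by the
fast Fourier transform. This computes $f=(f_l)_l$ from $u$ in
$O(K\log^2K)$ steps.

On $\supp f_l$ no $u_j$ belongs to $2\pi\beta(\mathbb Z+l/J)$. Thus this
support is a finite disjoint union of compact sets, each contained in a
cube of side $2\pi\beta$. Consequently, near $\pi^{-1}(\supp f_l)$ there
is a locally constant function $\vartheta_l$ with values in $[0,1)$ that
separates the points of each fiber. The maps $f_le^{i\vartheta_l}$ are
smooth on $M$ and induce $df_l^2$.

By Lemma \ref{perturb}, for small $\delta>0$ we have
$\frac12|du|^2-\delta|df|^2=|dF|^2$ for a map $F$ with values in
dimension $O(K\log^2K)$. Then
$(u/\sqrt2,(\sqrt\delta f_le^{i\vartheta_l})_l,F)$ is the desired
embedding.\qed

\noindent\emph{Proof of Theorem \ref{general}:} The space is a product
of a Euclidean space and irreducible factors, and the bounds are
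superadditive in $m$. Thus we may assume that it is irreducible, in
which case its invariant metric is unique up to scale. We use the
classification in \cite[Chapter X]{He}. The finitely many exceptional
spaces are covered by the theorem of Nash. A classical space is of one
of two kinds. Either it is the universal cover or the noncompact dual of
a Grassmannian, or it is a space $G/K$ or a compact group $G$, where $G$
has a standard representation of real dimension $\nu$ with
$\nu^2\leq Cm$.

For a compact Grassmannian with $k\leq m^{1/96}$, Proposition
\ref{compact} gives an embedding in dimension $O(m^{95/48})$. If
$k>m^{1/96}$, the standard embedding has dimension
$O(n^2)=O(m^2/k^2)=O(m^{95/48})$. Since $95/48<1.98$, Lemma \ref{cover}
gives the claim for the universal cover.

A compact space of the second kind finitely covers a submanifold of the
space of $\nu\times\nu$ matrices, isometrically up to scale. For a group
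this is given by the representation. Otherwise, it is given by the
representation composed with the Cartan map $aK\mapsto a\sigma(a)^{-1}$,
where $\sigma$ is the involution. Lemma \ref{cover} then gives dimension
$O(m\log^2m)$.

The noncompact duals of the Grassmannians are treated in Proposition
\ref{noncompact}. A noncompact space of the second kind is, up to scale,
a totally geodesic submanifold of $SL(\nu,\R)/SO(\nu)$. The latter is
totally geodesic in $SO_0(\nu,\nu)/(SO(\nu)\times SO(\nu))$, which is
the real domain $D$ with $k=n=\nu$. Proposition \ref{noncompact} gives
dimension $O(\nu^{23/6})=O(m^{23/12})$.\qed

\section{Appendix}

We explain why some identity like the one in Lemma \ref{identity} cannot
be avoided. Let $f$ be an isometric immersion with codimension $p$ of an
open subset of $\CP^n$, normalized to have holomorphic sectional
curvature $4$, and let $\alpha$ be its second fundamental form. Take
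orthogonal complex subspaces $V_1,V_2$ of a tangent space, both of real
dimension $r=2\lfloor n/2\rfloor$. For $X\in V_1$ and $Y\in V_2$, the
Gauss equation for the bisectional curvature reads
$$
2|X|^2|Y|^2=\<\alpha(X,Y),\alpha(JX,JY)\>-\<\alpha(X,JY),\alpha(JX,Y)\>.
$$
Hence the product of two sums of $r$ squares is a sum of $4p$ squares of
bilinear forms with complex coefficients.

This is the composition problem of Hurwitz. The classical constructions
use a number of squares of order $r^2/\log r$, and Hrube\v{s} \cite{Hr}
found formulas with $O(r^{1.62})$ squares. Thus every subquadratic
immersion of $\CP^n$ contains a subquadratic composition formula. In the
other direction, any lower bound for the complex Hurwitz problem gives
one for the codimension of $\CP^n$.

\begin{thebibliography}{99}

\bibitem{AK1} Y. Agaoka and E. Kaneda, \emph{Local isometric imbeddings
of the Cayley projective plane} (in Japanese), RIMS K\^oky\^uroku
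{\bf 1346} (2003).

\bibitem{AK2} Y. Agaoka and E. Kaneda, \emph{Local isometric imbeddings
of $P^2(H)$ and $P^2(Cay)$}, Hokkaido Math. J. {\bf 33} (2004),
399--412.

\bibitem{AK3} Y. Agaoka and E. Kaneda, \emph{A lower bound for the class
number of $P^n(C)$ and $P^n(H)$}, Hokkaido Math. J. {\bf 35} (2006),
753--766.

\bibitem{CD1} S. Chion and M. Dajczer, \emph{Real Kaehler submanifolds
in codimension up to four}, arXiv:2204.11287.

\bibitem{CD2} S. Chion and M. Dajczer, \emph{Non-holomorphic Kaehler
submanifolds of Euclidean space}, arXiv:2312.07287.

\bibitem{CLP} E. Croot, V. Lev and P. Pach, \emph{Progression-free sets
in $\mathbb Z_4^n$ are exponentially small}, Ann. of Math. {\bf 185}
(2017), 331--337.

\bibitem{DG} M. Dajczer and D. Gromoll, \emph{Real Kaehler submanifolds
in low codimension}, Differential Geom. Appl. {\bf 7} (1997), 389--395.

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer,
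1986.

\bibitem{Gu} M. G\"unther, \emph{Isometric embeddings of Riemannian
manifolds}, Proc. Internat. Congress Math. (Kyoto, 1990), 1137--1143.

\bibitem{He} S. Helgason, \emph{Differential geometry, Lie groups, and
symmetric spaces}, Academic Press, 1978.

\bibitem{Hr} P. Hrube\v{s}, \emph{A subquadratic upper bound on
sum-of-squares composition formulas}, 39th Computational Complexity
Conference, 2024.

\bibitem{HKP} H.-Y. Huang, R. Kueng and J. Preskill, \emph{Predicting
many properties of a quantum system from very few measurements}, Nature
Physics {\bf 16} (2020), 1050--1057.

\bibitem{Ko} S. Kobayashi, \emph{Isometric imbeddings of compact
symmetric spaces}, T\^ohoku Math. J. {\bf 20} (1968), 21--25.

\bibitem{Na1} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math.
{\bf 60} (1954), 383--396.

\bibitem{Na2} J. Nash, \emph{The imbedding problem for Riemannian
manifolds}, Ann. of Math. {\bf 63} (1956), 20--63.

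\bibitem{Os} P. Ostrand, \emph{Dimension of metric spaces and Hilbert's
problem 13}, Bull. Amer. Math. Soc. {\bf 71} (1965), 619--622.

\bibitem{YZ} J. Yan and F. Zheng, \emph{An extension theorem for real
K\"ahler submanifolds in codimension four}, Michigan Math. J. {\bf 62}
(2013), 421--441.

\end{thebibliography}
\end{document}
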